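\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\eee}{\mathrm{e}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rcov}{\rho_{\mathrm{cov}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Optimal Mixing of the Hard Disk Model up to Density $0.29$\\ via Positive Definite Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Markov chain which relocates one of $n$ hard disks to a random point of the torus mixes in $\Theta(n\log n)$ steps, from the worst initial state, at every density $\rho\le 0.29$. Hayes and Moore proved this for $\rho\le 0.154$. The main tool is a positive definite form in the births and deaths of the grand canonical model. It gives a uniform spectral gap at activity $10/3$, where the best previous bound was the spectral threshold $2.406\ldots$. We pass to a fixed number of disks by an entropy argument, which also gives $O(n\log n)$ mixing from exponentially warm starts throughout the range of spectral independence. Finally, we show that the worst-case bound fails from density $0.48$ on, well below the observed phase transition.
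\end{abstract}

\section{Introduction}

A hard disk configuration is a placement of $n$ equal disks on a torus with no overlaps. Simulations indicate that a uniformly random configuration behaves as a gas until the disks cover about $0.7$ of the area~\cite{BK}. Such simulations have relied on Markov chains since the work of Metropolis et al.~\cite{metropolis}, but proofs of rapid mixing reach only a small part of this range.

We study the chain that picks a random disk and tries to move it to a random point of the torus. Kannan, Mahoney and Montenegro~\cite{KMM} proved that it mixes in $O(n\log n)$ steps below density $1/8$, and Hayes and Moore~\cite{HM} raised this to $0.154$. The latter authors expressed the belief that the bound could be pushed past $1/4$. We prove it up to $0.29$. This is close to a natural landmark, the density $0.3023\ldots$ at which a configuration can first leave no room for another disk.

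A one-step coupling has to allow for the worst arrangement of disks around a disagreement. We work with equilibrium averages instead. We first bound the density fluctuations of a model in which disks are created and destroyed. We then show that this bound makes the relative entropy of the original chain decay at the optimal rate.

\section{Preliminaries}

\subsection{Packings and Free Area}

We scale lengths so that the disks have diameter $1$ and the torus $\TT$ has side $L$. A \emph{packing} is a set or tuple of centers at mutual distance at least $1$. With $n$ disks, the density is $\rho=\pi\nu/4$, where $\nu=n/L^2$. Throughout, $\rho$ is fixed and $L$ is large. The letters $c$ and $C$ denote positive constants that do not depend on $L$ and may change from line to line.

The \emph{free set} $F(\eta)$ of a finite set $\eta$ consists of the points at distance at least $1$ from $\eta$. We write $|\cdot|$ for both area and cardinality. For $D\subseteq\TT$, let $\sigma_{D,k}$ be the uniform distribution on packings in $D^k$. If we condition on, or \emph{pin}, a set $\xi$ of these centers, the others have law $\sigma_{D\cap F(\xi),\,k-|\xi|}$.

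Below the \emph{covering density} $\rcov=\pi/(6\sqrt3)\approx0.3023$, a constant fraction of the torus is always free.

\begin{lemma}\label{lem:free}
For each $\nu_1<2/(3\sqrt3)$ there is $c_1>0$ such that $|F(\eta)|\ge c_1(\nu_1L^2-|\eta|)$ for every finite $\eta\subset\TT$.
\end{lemma}

\begin{proof}
Choose $0<\epsilon\le1/2$ with $\nu_1(1+\epsilon)^2\le 2/(3\sqrt3)$. Let $\eta'$ be a maximal packing among the points farther than $1+\epsilon$ from $\eta$. The $\epsilon$-disks around $\eta'$ are disjoint and free, so $|F(\eta)|\ge\pi\epsilon^2|\eta'|$. The disks of radius $1+\epsilon$ around $\eta\cup\eta'$ cover $\TT$. A covering of the plane by equal disks has density at least $2\pi/(3\sqrt3)$~\cite{kershner}, so $|\eta|+|\eta'|\ge\nu_1L^2$.
\end{proof}

\subsection{The Global-Move Dynamics}

One step of the \emph{single-disk global-move dynamics} selects a uniform index $i$ and a uniform point of $\TT$, and moves disk $i$ there if the result is a packing. The chain is reversible for $\sigma_{\TT,n}$. Its mixing time $\tau$ is the number of steps needed to come within total variation distance $1/4$ of $\sigma_{\TT,n}$ from every initial packing. The bound we improve is the following.

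\begin{theorem}[Hayes and Moore~\cite{HM}]
If $\rho\le0.154483$, then $\tau=O(n\log n)$.
\end{theorem}

\noindent
Their proof is a path coupling, with a numerically optimized metric that depends on how far the disagreeing disk has been displaced. It bounds the acceptance probability below by $1-4\rho$, so in that form it cannot reach $1/4$ with any metric.

\subsection{The Grand Canonical Model}

Given a bounded measurable \emph{activity} $a:\TT\to[0,\infty)$, let $\mu_a$ be the Poisson process of intensity $a$ conditioned to be a packing, and let $\Exp_a$ be its expectation. For $\eta\sim\mu_a$, put $N=|\eta|$ and $\eta(\varphi)=\sum_{x\in\eta}\varphi(x)$. Let $b_x(\eta)=a(x)\one_{F(\eta)}(x)$. The Georgii--Nguyen--Zessin identity states that
\begin{equation}\label{eq:gnz}
\Exp_a\sum_{x\in\eta}\psi(x,\eta-x)=\Exp_a\int b_x(\eta)\,\psi(x,\eta)\dd x .
\end{equation}
We use three more standard consequences of the definition. Given the centers $\xi$ outside a set $B$, those inside have law $\mu_{a\one_{B\cap F(\xi)}}$. In particular, $B$ is empty with conditional probability at least $\exp(-\int_Ba)$. Also, $\Exp_a\prod_{x\in\eta}(1+\chi(x))\le\exp(\int a\chi)$ for $\chi\ge0$.

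We call a number $\lambda_1$ a \emph{gaseous activity} if there is a constant $C_0$ such that, for all large $L$, all $a\le\lambda_1$ and all bounded $\varphi$,
\begin{equation}\label{eq:si}
\Var_{\mu_a}\eta(\varphi)\le C_0\int\varphi^2 .
\end{equation}
This is a form of spectral independence; compare~\cite{KVZ}. We call $\rho$ a \emph{gaseous density} if there are $\lambda_0<\lambda_1$, with $\lambda_1$ gaseous, such that $\Exp_{\lambda_0}N\ge\nu L^2$ for all large $L$.

\section{Related Work}

Most progress since~\cite{HM} concerns the grand canonical model. Helmuth, Perkins and Petti~\cite{HPP} proved spatial mixing at activities $\lambda$ with $\pi\lambda<2$, and Michelen and Perkins~\cite{MP} proved uniqueness up to $\pi\lambda\approx3.23$. The strongest result we know of is that of G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJMPPS}. They prove uniqueness, analyticity and optimal mixing of block dynamics below the \emph{spectral threshold}, which for disks is $\pi\lambda\approx7.559$, or $\lambda\approx2.406$. They start from a spectral gap due to Kondratiev, Kuna and Ohlerich~\cite{KKO}, which comes from a Bochner identity; see also~\cite{BCDP}. We use the same identity, and pass the threshold by subtracting a second nonnegative form from it. The choice of this form by Fourier analysis is in the spirit of the bounds of Cohn and Elkies~\cite{CE}.

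For a fixed number of spheres, Kuchukova, Vempala and Zhang~\cite{KVZ} derive a polynomial-time sampler from a grand canonical spectral gap. Their algorithm is different from the chain studied here. The elementary estimate $\nu\ge\lambda/(1+\pi\lambda)$ converts the spectral threshold to a density of about $0.22$, and even our sharper estimate in Section~\ref{sec:density} converts it only to about $0.27$. That estimate follows the occupancy method of Jenssen, Joos and Perkins~\cite{JJP}, in which rearrangement inequalities were used by Gil Fern\'andez, Kim, Liu and Pikhurko~\cite{GKLP}.

On graphs, Jain, Michelen, Pham and Vuong~\cite{JMPV} proved optimal mixing for independent sets of a given size by transferring information from the grand canonical model. Our plan is similar. We use the entropic independence of Anari, Jain, Koehler, Pham and Vuong~\cite{AJKPV}, and the local-to-global recursion for entropy found there and in~\cite{CLV}. One difference is that we control only typical pinnings. A separate argument brings the chain to a state where the other pinnings can be ignored.

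\section{Main Result}

\begin{theorem}\label{thm:main}
For every fixed density $0<\rho\le0.29$, the single-disk global-move dynamics has mixing time $\tau=\Theta(n\log n)$.
\end{theorem}

\noindent
Thus the critical density in the sense of~\cite{HM} satisfies $\rho_c\ge0.29$. The lower bound on $\tau$ is coupon collecting, since a configuration with an unmoved disk lies in a null set. For the upper bound, we show in Sections~\ref{sec:gap}--\ref{sec:density} that every $\rho\le0.29$ is gaseous. We then apply the following theorem, proved in Sections~\ref{sec:ei} and~\ref{sec:dyn}.

\begin{theorem}\label{thm:transfer}
Let $\rho$ be a gaseous density.
\begin{enumerate}
\item[(a)] There is $\epsilon>0$ such that, from any initial law $\theta\le\eee^{\epsilon n}\sigma_{\TT,n}$, the dynamics is within total variation distance $1/n$ of $\sigma_{\TT,n}$ after $O(n\log n)$ steps.
\item[(b)] If also $\rho<\rcov$, then $\tau=O(n\log n)$.
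\end{enumerate}
\end{theorem}

One would like Theorem~\ref{thm:main} to hold up to the observed transition near $0.7$. We show in Section~\ref{sec:slow} that it does not.

\begin{theorem}\label{thm:slow}
If $0.48\le\rho<\pi/4$ and $n$ is a perfect square, then $\tau=\Omega(n^{3/2})$.
\end{theorem}

\subsection{A Positive Form in Births and Deaths}\label{sec:gap}

For a bounded function $f$ on packings and $x\in F(\eta)$, let $g_x(\eta)=f(\eta+x)-f(\eta)$. The birth--death generator, which is self-adjoint in $L^2(\mu_a)$, and its Dirichlet form are
\[
\cL f(\eta)=\int b_xg_x\dd x-\sum_{x\in\eta}g_x(\eta-x),\qquad
\cE=-\Exp_a[f\cL f]=\Exp_a\int b_xg_x^2\dd x .
\]

\begin{theorem}\label{thm:gap}
For all large $L$, all activities $a\le10/3$ and all bounded $f$, we have $\Var_{\mu_a}f\le2000\,\cE$. In particular, taking $f=\eta(\varphi)$, the activity $10/3$ is gaseous.
\end{theorem}

We keep track of where the births and deaths occur, by means of the random signed measures
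\[
U=b_xg_x\dd x,\qquad V=\sum_{x\in\eta}g_x(\eta-x)\,\delta_x,\qquad \Delta=U-V .
\]
Thus $\cL f=\Delta(\TT)$. Let $K$ be the indicator that $|x-y|<1$, and let $\bar K=1-K$. For free points $x,y$ at distance at least $1$, set
\[
h=f(\eta+x+y)-f(\eta+x)-f(\eta+y)+f(\eta),\qquad u=\frac{g_x+g_y}2,\qquad v=\frac{g_x-g_y}2 .
\]
Adding $y$ changes $g_x$ to $g_x+h$, and likewise with $x$ and $y$ exchanged. Write $\langle\psi\rangle=\Exp_a\iint b_xb_y\,\psi\dd x\dd y$. For a bounded radial kernel $G$, write $G[U,V]=\Exp_a\iint G(x-y)\,U(\mathrm dx)V(\mathrm dy)$. Identity~\eqref{eq:gnz} gives
\begin{gather*}
G[U,U]=\langle Gg_xg_y\rangle,\qquad G[U,V]=\langle\bar KG\,(g_x+h)g_y\rangle,\\
G[V,V]=G(0)\cE+\langle\bar KG\,(g_x+h)(g_y+h)\rangle .
\end{gather*}
Therefore
\begin{align}
G[U,\Delta]&=\langle KGg_xg_y\rangle-\langle\bar KG\,hu\rangle,\label{eq:UD}\\
G[\Delta,\Delta]&=G(0)\cE+\langle KGg_xg_y\rangle+\langle\bar KG\,h^2\rangle .\label{eq:DD}
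\end{align}
The case $G=1$ of~\eqref{eq:DD} is the Bochner identity
\begin{equation}\label{eq:bochner}
\Exp_a(\cL f)^2=\cE+\langle Kg_xg_y\rangle+\langle\bar Kh^2\rangle .
\end{equation}
The spectral threshold is obtained by dropping the last term and bounding the middle one by the most negative Fourier coefficient of $K$. We instead cancel the middle term with a nonnegative form in the pair $(U,\Delta)$, and use the last term to absorb most of what remains.

In this subsection and the next, let $\lambda=10/3$ and $\alpha=0.0672\,\pi$. We define radial kernels on $\mathbb R^2$ in terms of the squared radius $s=r^2$:
\begin{gather*}
Y=\frac2{15}\Bigl(1+\frac{4s}3\Bigr)^2\eee^{-4s/3},\qquad
P=\frac{390-108\,(3s/4)+243\,(3s/4)^2}{2048}\,\eee^{-3s/4},\qquad \zeta=0.65\,Y^2,\\
W=\begin{cases}1-2Y-P&\text{if } r<1,\\-\zeta&\text{if } r\ge1,\end{cases}\qquad
\beta_-=\frac{(3-s)_+}{140},\qquad \beta_+=\zeta-\beta_- .
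\end{gather*}
Write $\widehat G(q)=\int G(x)\,\eee^{-iq\cdot x}\dd x$. The next lemma, proved in Section~\ref{sec:kernels}, lists all that we need about these kernels.

\begin{lemma}\label{lem:kernels}
\begin{enumerate}
\item[(i)] The matrix $\begin{pmatrix}\alpha+\widehat W&\widehat Y\\ \widehat Y&\widehat P\end{pmatrix}$ is positive semidefinite at every frequency.
\item[(ii)] For $r\ge1$ we have $\beta_+\ge0$, $P<1$ and $(Y+\beta_-)^2\le2\zeta(1-P)$.
\item[(iii)] $\lambda\int_{1<r<\sqrt3}\beta_+\le0.09$ and $\lambda\int_{r>\sqrt3}\beta_+\le0.015$.
\end{enumerate}
\end{lemma}

We also use the fact that a point cannot have both many nearby disks and much nearby free area.

\begin{lemma}\label{lem:reuleaux}
For every packing $\eta$ and every $x\in F(\eta)$,
\[
\lambda\int_{y\in F(\eta),\ |y-x|\ge1}\beta_+(y-x)\dd y+\sum_{y\in\eta}\beta_-(y-x)\le0.105 .
\]
\end{lemma}

\begin{proof}
Place $x$ at the origin of the complex plane. For each direction $\phi$, let $\Gamma_\phi$ be the set of points at distance less than $1$ from each of $\eee^{i(\phi\pm\pi/6)}$ and $\sqrt3\,\eee^{i\phi}$. This is an open Reuleaux triangle of width $1$, so it contains at most one center. If it contains one, then no point $r\eee^{i\phi}$ with $1<r<\sqrt3$ is free, because these points lie in $\Gamma_\phi$. Let $w$ be the fraction of directions for which this happens. By Lemma~\ref{lem:kernels}, the first term is at most $0.09(1-w)+0.015$.

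A center at radius $r\in[1,\sqrt3]$ lies in $\Gamma_\phi$ for a fraction $\omega=(\psi-\pi/6)/\pi$ of the directions, where $\psi=\arccos(r/2)$. These fractions sum to $w$. Since $3-r^2=1-2\cos2\psi\le4(\psi-\pi/6)$, we have $\beta_-\le4\pi\omega/140\le0.09\,\omega$. So the second term is at most $0.09\,w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
If the kernels are periodized over $\TT$, then Parseval's identity and Lemma~\ref{lem:kernels}(i) give
\[
\alpha\,\Exp_a\int(b_xg_x)^2\dd x+W[U,U]+2Y[U,\Delta]+P[\Delta,\Delta]\ge0 .
\]
The first term is at most $\alpha\lambda\cE$. Evaluating the kernels at the torus distance, in place of periodizing them, changes each by $O(\eee^{-cL^2})$ uniformly. By Cauchy--Schwarz, the total variations of $U$ and $V$ have second moments $O(L^2)\cE$, so this change costs $o(1)\cE$. Now apply~\eqref{eq:UD} and~\eqref{eq:DD}, and recall that $W+2Y+P=1$ for $r<1$:
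\[
0\le\bigl(\alpha\lambda+P(0)+o(1)\bigr)\cE+\langle Kg_xg_y\rangle+\bigl\langle\bar K\,(Ph^2-2Yhu-\zeta g_xg_y)\bigr\rangle .
\]
Subtracting this from~\eqref{eq:bochner} yields
\begin{equation}\label{eq:subtract}
\Exp_a(\cL f)^2\ge\bigl(1-\alpha\lambda-P(0)-o(1)\bigr)\cE+\langle\bar KR\rangle,\qquad
R=(1-P)h^2+2Yhu+\zeta(u^2-v^2).
\end{equation}
Put $R'=\beta_+(u^2+v^2)+\beta_-((u+h)^2+v^2)$. By Lemma~\ref{lem:kernels}(ii),
\[
R+R'=(1-P+\beta_-)h^2+2(Y+\beta_-)hu+2\zeta u^2\ge0 .
\]
On the other hand, symmetry in $x$ and $y$, identity~\eqref{eq:gnz} and Lemma~\ref{lem:reuleaux} give
\begin{align*}
\langle\bar KR'\rangle&=\bigl\langle\bar K\,(\beta_+g_x^2+\beta_-(g_x+h)^2)\bigr\rangle\\
&=\Exp_a\int b_xg_x^2\Bigl(\int\bar K\,b_y\,\beta_+(y-x)\dd y+\sum_{y\in\eta}\beta_-(y-x)\Bigr)\dd x\le0.105\,\cE .
\end{align*}
Since $\alpha\lambda<0.7038$ and $P(0)<0.1905$, inequality~\eqref{eq:subtract} gives $\Exp_a(\cL f)^2\ge(0.0007-o(1))\cE\ge\cE/2000$.

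The operator $-\cL$ is bounded, because $N$ is. It follows that its spectrum misses $(0,1/2000)$. Its kernel consists of the constants, since deaths lead from every packing to the empty one, which has positive probability.
\end{proof}

We record one more consequence of~\eqref{eq:bochner}. For $f=N$ we have $\cE=\Exp_aN$ and $\Exp_a(\cL N)^2\le(1+\pi\sup a)\,\Exp_aN$. Since $\cE=-\operatorname{Cov}(N,\cL N)$, Cauchy--Schwarz gives, for every activity,
\begin{equation}\label{eq:varlower}
\Var_{\mu_a}N\ge\frac{\Exp_aN}{1+\pi\sup a}.
\end{equation}

\subsection{Verification of the Kernels}\label{sec:kernels}

\begin{proof}[Proof of Lemma~\ref{lem:kernels}]
We start with (ii). Put $t=4s/3$, and first let $1\le s<3$. The derivative of $\zeta/\beta_-$ has the sign of $(2t-3)(t-3)$. So this ratio is least at $s=1$ or at $s=9/4$, where it exceeds $1.6$ and $1.3$ respectively. Hence $\beta_+\ge0$. The derivative of $Y/\beta_-$ has the sign of $t^2-4t+5>0$, and evaluating at $s=1$ gives $\beta_-\le0.075\,Y$. Both conclusions are trivial for $s\ge3$. The derivative of $P$ is an exponential times a negative quadratic with no real root, so $P\le P|_{s=1}<0.103$ for $s\ge1$. Part (ii) now follows from $1.075^2<1.3\cdot0.897$.

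For (iii), put $w=1+t$. Then
\[
\int_s^\infty Y^2\dd s=\frac{\eee^{-2t}}{75}\Bigl(\frac{w^4}2+w^3+\frac{3w^2}2+\frac{3w}2+\frac34\Bigr),
\]
so $\int_1^3Y^2\dd s<0.0349$ and $\int_3^\infty Y^2\dd s<0.0022$. The area element is $\pi\dd s$, and $\pi\lambda<10.472$. The two quantities in (iii) are thus at most $10.472\,(0.65\cdot0.0349-1/70)<0.09$ and $10.472\cdot0.65\cdot0.0022<0.015$.

For (i), let $q$ now denote the length of the frequency vector. The transform of $(\gamma s)^j\eee^{-\gamma s}$ is $(\pi/\gamma)\,j!\,\mathsf L_j(z)\,\eee^{-z}$, where $z=q^2/(4\gamma)$ and $\mathsf L_j$ is the Laguerre polynomial. This gives
\[
\widehat Y=\frac\pi2\Bigl(1-\frac{3q^2}{16}\Bigr)\Bigl(1-\frac{3q^2}{80}\Bigr)\eee^{-3q^2/16},\qquad
\widehat P=\frac\pi2\Bigl(1-\frac{3q^2}{16}\Bigr)^2\eee^{-q^2/3}.
\]
So it suffices to prove
\begin{equation}\label{eq:fourier}
\frac{\alpha+\widehat W(q)}\pi\ge\frac12\Bigl(1-\frac{3q^2}{80}\Bigr)^2\eee^{-q^2/24}.
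\end{equation}

We have $W=Q\one_{r<1}-\zeta$, where $Q=1-2Y-P+\zeta$. On $0\le s\le1$ we compare $Q$ with the cubic
\[
Q_0=0.5385-0.102\,(1-s)+0.1\,(1-s)^2+0.018\,(1-s)^3 .
\]
At $s=0,\frac18,\dots,1$, the values of $10^5(Q-Q_0)$ are, to within $1$,
\[
-4,\quad 39,\quad 9,\quad -24,\quad -31,\quad -15,\quad 9,\quad 17,\quad -20,
\]
and $|(Q-Q_0)''|\le0.2$ on $[0,1]$. Linear interpolation gives $\int_0^1|Q-Q_0|\dd s<0.0005$.

By Sonine's formula, the transform of $(1-s)^j\one_{r<1}$ is $\pi2^{j+1}j!\,J_{j+1}(q)/q^{j+1}$, where $J_j$ is the Bessel function. Hence~\eqref{eq:fourier} follows once we show that $\Phi\ge0.0005$, where, with $z=3q^2/32$,
\begin{align*}
\Phi(q)={}&0.0672+1.077\,\frac{J_1(q)}q-0.408\,\frac{J_2(q)}{q^2}+1.6\,\frac{J_3(q)}{q^3}+1.728\,\frac{J_4(q)}{q^4}\\
&-\frac{13}{3000}\Bigl(\frac{21}2-23z+\frac{21}2z^2-\frac32z^3+\frac{z^4}{16}\Bigr)\eee^{-z}
-\frac12\Bigl(1-\frac{3q^2}{80}\Bigr)^2\eee^{-q^2/24}.
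\end{align*}

For $q\ge12$ we use Landau's bound $|J_j(q)|\le0.786\,q^{-1/3}$~\cite{landau}. The Bessel terms total at most $0.033$ in absolute value, and the last two terms at most $0.025$. So $\Phi>0.009$ there.

For $q\le12$ we interpolate. We can write
\[
\Phi(q)=0.0672+\int_0^\infty\bigl(Q_0\one_{s<1}-\zeta-Q_1\bigr)J_0(q\sqrt s)\dd s,\qquad
Q_1=\bigl(2.46-4.32\,(6s)+2.43\,(6s)^2\bigr)\eee^{-6s}.
\]
The three functions $Q_0\one_{s<1}$, $\zeta$ and $Q_1$ are nonnegative, and their integrals against $s\dd s$ are at most $0.278$, $0.055$ and $0.234$. Since $|J_0''|\le1/2$, we get $|\Phi''|\le0.29$. Consequently $\Phi\ge0.0005$ on an interval of length $\ell$ whenever $10^4\Phi\ge5+370\,\ell^2$ at both ends. Every two consecutive entries of Table~\ref{tab} satisfy this condition.
\end{proof}

\begin{table}[ht]
\[
\begin{array}{|c|cccccccccc|}
\hline
q&0&1&2&3&3.5&4&4.4&4.7&4.9&5\\
10^4\Phi&470&523&557&415&291&167&87&45&28&22\\ \hline
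q&5.1&5.2&5.3&5.4&5.6&5.8&6&6.4&6.8&7.5\\
10^4\Phi&19&18&19&22&34&52&75&133&195&281\\ \hline
q&8&8.5&9&9.5&10&10.4&10.8&11.2&11.6&12\\
10^4\Phi&304&289&243&181&123&92&85&107&158&236\\ \hline
\end{array}
\]
\caption{Values of $10^4\Phi(q)$, to within $1$. They can be checked from standard tables of $J_0$ and $J_1$, using $J_{j+1}=(2j/q)J_j-J_{j-1}$.}
\label{tab}
\end{table}

\subsection{From Activity to Density}\label{sec:density}

\begin{lemma}\label{lem:density}
At activity $\lambda=3.33$ and for $L\ge4$, we have $\frac\pi4\Exp_\lambda N/L^2>0.29$. Hence every $\rho\le0.29$ is gaseous.
\end{lemma}

\begin{proof}
Put $\bar\nu=\Exp_\lambda N/L^2$. Let $B$ be a disk of radius $1$, and let $p_j$ be the probability that it contains exactly $j$ centers. Translation invariance and~\eqref{eq:gnz} give $\sum_jjp_j=\pi\bar\nu$ and $\bar\nu=\lambda p_0$.

Let $A=B\cap F(\eta\setminus B)$ and $Z(A)=\iint_{A\times A}\bar K$. Let $\Exp'$ denote expectation given that $B$ is empty, and put $m=\Exp'|A|$. The conditional law of the centers in $B$ gives
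\[
p_1=\lambda p_0m=\bar\nu m,\qquad 2p_2=\lambda^2p_0\,\Exp'Z(A)=\bar\nu\lambda\,\Exp'Z(A).
\]
By the Riesz rearrangement inequality~\cite[Theorem 3.7]{LL}, a disk maximizes $\iint_{A\times A}K$ among sets of given area. Thus $Z(A)\ge z(|A|)$, where $z(m)$ is the value of $Z$ on a disk of area $m$. The function $z$ is increasing and convex. Indeed, $z'(m)$ is twice the area of the part of the disk at distance at least $1$ from a boundary point, and this area grows with $m$. So $p_1+2p_2\le\pi\bar\nu$ and Jensen's inequality imply
\[
m+\lambda z(m)\le\pi .
\]
The distribution of the distance between two random points of a disk gives, for $m\ge\pi/4$,
\[
z(m)=\frac{2m^2}\pi\Bigl((1+2t^2)\,t\sqrt{1-t^2}-(4t^2-1)\arccos t\Bigr),\qquad t=\sqrt{\frac\pi{4m}} .
\]
In particular $z(1.67)>0.444$. As $1.67+3.33\cdot0.444>\pi$, we conclude that $m<1.67$. Finally,
\[
\pi\bar\nu\ge p_1+2(1-p_0-p_1)=2-\frac{2\bar\nu}\lambda-\bar\nu m,
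\qquad\text{so}\qquad
\frac{\pi\bar\nu}4\ge\frac{\pi/2}{\pi+1.67+2/3.33}>0.2902 .
\]
The last assertion follows from Theorem~\ref{thm:gap}, with $\lambda_0=3.33$ and $\lambda_1=10/3$.
\end{proof}

\subsection{Entropic Independence for a Fixed Number of Disks}\label{sec:ei}

Write $H(\theta\mid\sigma)$ for relative entropy. We often use the variational inequality $H(\theta\mid\sigma)\ge\Exp_\theta X-\log\Exp_\sigma\eee^X$. Let $\theta_i$ and $\sigma_i$ denote the marginals of the $i$th disk. We say that $\sigma=\sigma_{D,k}$ is \emph{$\kappa$-entropically independent} if
\[
\sum_{i=1}^kH(\theta_i\mid\sigma_i)\le\kappa\,H(\theta\mid\sigma)
\]
for every law $\theta$ with bounded density relative to $\sigma$. We prove this with $\kappa=O(1)$ when $k$ is of order $L^2$, and with $\kappa$ close to $1$ when the disks are sparse. The first case needs an estimate on the distribution of $N$.

\begin{lemma}\label{lem:count}
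Fix $\delta,\lambda_0,A>0$. Let $\mu=\mu_{\lambda\one_D}$, where $\delta\le\lambda\le\lambda_0$ and $|D|\ge\delta L^2$. Then $\mu(N=j)\le C/L$ for all $j$. If also $\Var_\mu N\le AL^2$, then $\mu(N=j)\ge c/L$ whenever $|j-\Exp_\mu N|\le AL$.
\end{lemma}

\begin{proof}
Let $p_j=\mu(N=j)$, and let $v_j$ be the mean of $|D\cap F|$ under $\sigma_{D,j}$. Then $p_{j+1}/p_j=\lambda v_j/(j+1)$. Under $\sigma_{D,j+1}$, the first $j$ centers have law $\sigma_{D,j}$ biased by $|D\cap F|$. This bias can only increase the mean free area, and the last center removes area at most $\pi$. Hence $v_{j+1}\ge v_j-\pi$.

Let $j_0$ maximize $p_j$. Then $\lambda v_{j_0-1}\ge j_0$ and $\lambda v_{j_0}\le j_0+1$. Since $v_j\ge|D|-\pi j$, we have $j_0\ge cL^2$. For $1\le i=O(L)$ it follows that
\[
\frac{p_{j_0+i}}{p_{j_0+i-1}}\ge\frac{j_0-\pi\lambda i}{j_0+i},\qquad
\frac{p_{j_0-i}}{p_{j_0-i+1}}\ge\frac{j_0+1-i}{j_0+1+\pi\lambda i},
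\]
and therefore $p_{j_0\pm i}\ge p_{j_0}\eee^{-Ci^2/L^2}$. Summing over $i\le L$ gives $p_{j_0}\le C/L$.

Under the variance bound, Chebyshev's inequality gives $p_{j_0}\ge c/L$. The interval $|j-j_0|\le L$ then has probability at least $c$, so Chebyshev's inequality also gives $|j_0-\Exp_\mu N|\le CL$. The lower bound on $p_{j_0\pm i}$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:dense}
Fix $\delta,C_0>0$ and $\lambda_0<\lambda_1$. Suppose that~\eqref{eq:si} holds for all $a\le\lambda_1\one_D$, and that $\delta L^2\le k\le\Exp_{\lambda_0\one_D}N$. Then $\sigma=\sigma_{D,k}$ is $C$-entropically independent, where $C$ depends only on the fixed constants.
\end{lemma}

\begin{proof}
Choose $\lambda\le\lambda_0$ so that $N$ has mean $k$ under $\mu=\mu_{\lambda\one_D}$. Since $k\le\lambda|D|$, both $\lambda$ and $|D|/L^2$ are bounded below. Apart from labels, $\sigma$ is $\mu$ conditioned on $N=k$. We draw two consequences from Lemma~\ref{lem:count}.

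First, by~\eqref{eq:gnz}, the Lebesgue density of $k\sigma_1$ at $x\in D$ is
\[
\lambda\,\mu(x\in F)\,\frac{\mu(N=k-1\mid x\in F)}{\mu(N=k)} .
\]
Here $\mu(x\in F)\ge\eee^{-\pi\lambda}$. Conditioning on this event deletes a unit disk from $D$, and by Cauchy--Schwarz it shifts the mean of $N$ by $O(L)$. So this density lies between $c$ and $C$.

Second, cut the torus into two vertical bands that divide $D$ into parts $D_1,D_2$ of equal area. Given $\eta\cap D_j$, the other centers form a grand canonical model on a set of area at least $|D|/2-2L$. Thus $\mu(N=k\mid\eta\cap D_j)\le C\mu(N=k)$, which means that
\begin{equation}\label{eq:half}
\Exp_\sigma G\le C\,\Exp_\mu G\quad\text{for every $G\ge0$ that depends only on $\eta\cap D_j$.}
\end{equation}

Let $\varphi$ be supported on $D_j$, with $|\varphi|\le\log(\lambda_1/\lambda_0)$, and put $X=\eta(\varphi)-\Exp_\mu\eta(\varphi)$. Applying~\eqref{eq:si} to the activities $\lambda\eee^{t\varphi}\one_D$, $0\le t\le1$, gives $\log\Exp_\mu\eee^X\le C\|\varphi\|_2^2$. Put $m=\Exp_\sigma X$. By~\eqref{eq:half}, applied to $X^2$ and to $\eee^X-1-X$, we have $|m|\le C\|\varphi\|_2$ and
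\[
\Exp_\sigma\eee^{X-m}\le\eee^{-m}(1+m)+C\eee^{|m|}\bigl(\eee^{C\|\varphi\|_2^2}-1\bigr)\le\eee^{C'\|\varphi\|_2^2}.
\]
Cauchy--Schwarz removes the restriction on the support. So for all $\varphi$ with $\sup|\varphi|$ below a small constant,
\begin{equation}\label{eq:mgf}
\log\Exp_\sigma\eee^{\eta(\varphi)}\le k\int\varphi\dd\sigma_1+Ck\int\varphi^2\dd\sigma_1 .
\end{equation}

Now let $H=H(\theta\mid\sigma)$, let $\bar\theta=\frac1k\sum_i\theta_i$, and let $f=\mathrm d\bar\theta/\mathrm d\sigma_1$. Put $\psi=\min(f-1,1)$, so that $|\psi|\le1$ and $\psi^2\le\psi\cdot(f-1)$. The variational inequality and~\eqref{eq:mgf}, with $\varphi$ a small constant multiple of $\psi$, give
\begin{equation}\label{eq:small}
k\int_{f\le2}(f-1)^2\dd\sigma_1+k\int_{f>2}(f-1)\dd\sigma_1\le CH .
\end{equation}
For the large values of $f$, let $\chi=(f-1)\one_{D_j\cap\{f>2\}}$. By~\eqref{eq:half},
\[
\Exp_\sigma\prod_{x\in\eta}(1+\chi(x))\le1+C\bigl(\eee^{\lambda\int\chi}-1\bigr)\le\exp\Bigl(C'k\int\chi\dd\sigma_1\Bigr).
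\]
The variational inequality and~\eqref{eq:small} then give $k\int_{D_j\cap\{f>2\}}f\log f\dd\sigma_1\le CH$ for $j=1,2$. Since $f\log f-f+1\le(f-1)^2$, we conclude that $kH(\bar\theta\mid\sigma_1)\le CH$.

It remains to account for the labels, since
\[
\sum_iH(\theta_i\mid\sigma_1)=kH(\bar\theta\mid\sigma_1)+\sum_iH(\theta_i\mid\bar\theta).
\]
Carlen, Lieb and Loss~\cite{CLL} proved that $\Exp\prod_if_i(\varpi(i))\le\prod_i(\Exp f_i(\varpi(i))^2)^{1/2}$ for a uniform permutation $\varpi$. By duality, for any random permutation, the relative entropies of the $k$ coordinates sum to at most twice that of the permutation, all taken with respect to uniform laws. Apply this to the labelling under $\theta$, given the unlabelled packing, and then average. Joint convexity and the chain rule give $\sum_iH(\theta_i\mid\bar\theta)\le2H$.
\end{proof}

\begin{lemma}\label{lem:dilute}
There are absolute constants $\epsilon_0,C>0$ such that $\sigma=\sigma_{D,k}$ is $(1+Ck/|D|)$-entropically independent whenever $k\le\epsilon_0|D|$.
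\end{lemma}

\begin{proof}
Put $\epsilon=k/|D|$ and let $\upsilon$ be uniform on $D$. Given the others, each center is uniform on a set $F\subseteq D$ with $\upsilon(F)\ge1-\pi\epsilon$. A union bound shows that a given point of $D$ lies in $F$ with probability $1-O(\epsilon)$. Hence $\mathrm d\sigma_1/\mathrm d\upsilon=1+O(\epsilon)$. Let $f_i=\mathrm d\theta_i/\mathrm d\sigma_1$ and $H_i=H(\theta_i\mid\sigma_1)$. By the variational inequality, it is enough to show that
\begin{equation}\label{eq:product}
\log\Exp_\sigma\prod_if_i(x_i)\le C\epsilon\sum_iH_i .
\end{equation}

We first truncate. Let $m_i=\int(f_i-2)_+\dd\sigma_1$ and $\psi_i=\min(f_i,2)+m_i-1$. Then $-1\le\psi_i\le2$ and $\int\psi_i\dd\sigma_1=0$. Comparison with $f\log f-f+1$ shows that $m_i$ and $\int\psi_i^2\dd\sigma_1$ are at most $CH_i$. For any set $F$ as above,
\[
\int_F(f_i-1-\psi_i)\dd\upsilon\le(1+C\epsilon)m_i-m_i\upsilon(F)\le C'\epsilon m_i,\qquad
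\int_F(1+\psi_i)\dd\upsilon\ge\frac12 .
\]
So we may replace the $f_i$ by $1+\psi_i$ one at a time, at a total cost of $C\epsilon\sum_im_i$ in~\eqref{eq:product}.

Let $G(t)=\log\Exp_\sigma\prod_i(1+t\psi_i(x_i))$, so that $G(0)=G'(0)=0$. For $0\le t<1$, let the subscript $t$ refer to $\sigma$ reweighted by this product, and put $\varphi_i=\psi_i(x_i)/(1+t\psi_i(x_i))$. Then
\[
G''(t)=\Var_t\Bigl(\sum_i\varphi_i\Bigr)-\sum_i\Exp_t\varphi_i^2 .
\]
The conditional law of $x_i$ given the other centers has $\upsilon$-density at most $C(1+t\psi_i)$. Moving one other center changes this law by at most $C/|D|$ in total variation. So the heat-bath chain, defined on all of $D^k$, contracts Hamming distance by the factor $1-(1-C\epsilon)/k$. Its spectral gap is therefore at least $(1-C\epsilon)/k$; the proof of~\cite[Theorem 13.1]{LPW} applies, as bounded functions are Lipschitz. This gives $\Var_t(\sum_i\varphi_i)\le(1+C\epsilon)\sum_i\Exp_t\varphi_i^2$. Hence
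\[
G''(t)\le\frac{C\epsilon}{1-t}\sum_i\int\psi_i^2\dd\sigma_1 ,
\]
and $G(1)=\int_0^1(1-t)G''(t)\dd t\le C\epsilon\sum_iH_i$. This proves~\eqref{eq:product}.
\end{proof}

For a set $S$ of indices, let $H_S$ be the relative entropy of $\theta(\cdot\mid x_S)$ with respect to $\sigma(\cdot\mid x_S)$. It is a function of the pinned centers $x_S$. Write $-i$ for the set of all indices other than $i$, and define
\[
I(\theta)=\sum_i\Exp_\theta H_{-i}.
\]
If $\theta\le M\sigma$ and $B$ is an event determined by $x_S$, then
\begin{equation}\label{eq:bad}
\Exp_\theta[\one_BH_S]\le M\sigma(B).
\end{equation}
Indeed, if $f$ is the density of the law of $x_S$ under $\theta$ relative to that under $\sigma$, then $fH_S\le f\log(M/f)\le M$.

\begin{lemma}\label{lem:global}
Fix $A\ge1$, let $m\ge4A$, and let $\sigma=\sigma_{D,m}$. Suppose that for each $2\le k\le m$, when $m-k$ centers drawn from $\sigma$ are pinned, the law of the rest is $(1+Ak/m)$-entropically independent except with probability $\gamma$. Then every $\theta\le M\sigma$ satisfies
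\[
H(\theta\mid\sigma)\le\eee^{4A}\bigl(I(\theta)+m^2M\gamma\bigr).
\]
\end{lemma}

\begin{proof}
Let $e_k$ be the average of $\Exp_\theta H_S$ over sets $S$ of size $m-k$. Thus $e_m=H(\theta\mid\sigma)$ and $e_1=I(\theta)/m$. By the chain rule, revealing one more uniformly chosen disk removes at most a fraction $1/k+A/m$ of $H_S$, unless $x_S$ is exceptional. With~\eqref{eq:bad}, this gives
\[
e_{k-1}\ge\Bigl(1-\frac1k-\frac Am\Bigr)e_k-M\gamma\ge\Bigl(1-\frac1k\Bigr)\Bigl(1-\frac{2A}m\Bigr)e_k-M\gamma .
\]
Iterating, $e_1\ge\eee^{-4A}e_m/m-mM\gamma$.
\end{proof}

\subsection{Analysis of the Dynamics}\label{sec:dyn}

Now let $\sigma=\sigma_{\TT,n}$ and $H(\theta)=H(\theta\mid\sigma)$. When disk $i$ is selected, it is resampled from its conditional law with probability $|F(x_{-i})|/L^2$, and otherwise stays where it is. By convexity, the law $\theta'$ after one step satisfies
\begin{equation}\label{eq:step}
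H(\theta')\le H(\theta)-\frac1n\sum_i\Exp_\theta\Bigl[\frac{|F(x_{-i})|}{L^2}\,H_{-i}\Bigr].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}(a)]
Take $\lambda_0<\lambda_1$ from the definition of a gaseous density, and fix $\lambda'$ strictly between them. Choose $\lambda\le\lambda_0$ with $\Exp_\lambda N=n$. By Lemma~\ref{lem:count}, $\mu_\lambda(N=n)\ge c/L$. We verify the hypothesis of Lemma~\ref{lem:global} with $\gamma=\eee^{-cn}$.

Divide $\TT$ into squares of side between $3$ and $4$. Under $\mu_\lambda$, each square is empty with probability at least $\eee^{-16\lambda_0}$, whatever happens elsewhere. An empty square contains a free unit square. Comparison with a binomial variable gives a constant $p>0$ such that
\begin{equation}\label{eq:freetail}
\sigma\bigl(|F|<pL^2\bigr)\le CL\,\mu_\lambda\bigl(|F|<pL^2\bigr)\le\eee^{-cn}.
\end{equation}
Removing disks only enlarges $F$. So Lemma~\ref{lem:dilute} covers all $k\le\delta L^2$, where $\delta=\epsilon_0p$.

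For $k>\delta L^2$, Lemma~\ref{lem:dense} applies to a pinned set $\xi$, with $\lambda'$ in place of $\lambda_0$, unless $D=F(\xi)$ satisfies $\Exp_{\lambda'\one_D}N<k$. Call such a set $\xi$ \emph{bad}. For bad $\xi$, let $m(t)$ be the mean of $N$ at activity $\eee^t\one_D$, and put $t'=\log\lambda'$. Since $m'(t)$ is the variance of $N$, inequality~\eqref{eq:varlower} gives $m(t)\le k\eee^{-c(t'-t)}$ for $t\le t'$. Hence, for $t\le\log\lambda_0$,
\begin{equation}\label{eq:chernoff}
\mu_{\eee^t\one_D}(N=k)=\mu_{\lambda'\one_D}(N=k)\exp\Bigl(-\int_t^{t'}(k-m(s))\dd s\Bigr)\le\eee^{-ck}.
\end{equation}
Draw $\eta\sim\mu_\lambda$, and put each center into $\xi$ independently with probability $1-k/n$. Given $\xi$, the other centers follow the grand canonical law with activity $(\lambda k/n)\one_{F(\xi)}$. The event $E=\{|\xi|=n-k,\ |\eta|=n\}$ has probability at least $c/(Ln)$. Given $E$, the set $\xi$ is distributed as $n-k$ centers drawn from $\sigma$. By~\eqref{eq:chernoff}, the probability that $E$ occurs and $\xi$ is bad is at most $\eee^{-ck}$. So bad pinnings have $\sigma$-probability at most $\eee^{-c'n}$, as required.

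The bound $\theta\le\eee^{\epsilon n}\sigma$ is preserved by the dynamics. If $\epsilon$ is small enough, then Lemma~\ref{lem:global}, together with~\eqref{eq:bad}, \eqref{eq:step} and~\eqref{eq:freetail}, gives
\[
H(\theta')\le(1-c/n)H(\theta)+\eee^{-cn}.
\]
Initially $H\le\epsilon n$, so $H\le n^{-2}$ after $O(n\log n)$ steps. Pinsker's inequality completes the proof.
\end{proof}

To reach a warm start we need an entropy inequality for all laws, but we can afford an error that is a small multiple of $n$. We get one by cutting the torus into bounded squares. This step does not require $\rho$ to be gaseous.

\begin{lemma}\label{lem:coarse}
Let $\rho<\rcov$. For each $\delta>0$ there is a constant $C_\delta$ such that $H(\theta)\le C_\delta I(\theta)+\delta n$ for every $\theta$ with bounded density.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:free} with some $\nu_1>\nu$, and put $p=c_1(\nu_1-\nu)$. Any $n$ or fewer centers leave free area at least $pL^2$. Fix a large integer $\ell\ge12/p$. In this proof, only constants with subscript $\ell$ may depend on $\ell$.

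Divide each axis into $\ell\lfloor L/\ell\rfloor$ equal intervals, whose length lies in $[1,2]$. For $1\le j\le\ell$, let $G_j$ be the union of the horizontal and vertical strips with index congruent to $j$ modulo $\ell$. Each point lies in at most two of these grids. Each grid has area at most $2L^2/\ell$, and its $1$-neighborhood has area at most $6L^2/\ell$. Let $T_j$ be the map that records each coordinate lying in $G_j$ and replaces the others by a blank. The chain rule gives
\begin{equation}\label{eq:split}
H(\theta)=H(T_j\theta\mid T_j\sigma)+\Exp_\theta\,H\bigl(\theta(\cdot\mid T_j)\bigm|\sigma(\cdot\mid T_j)\bigr).
\end{equation}

\emph{The second term.} The grid contains $O(L^2/\ell)$ centers, so at least $n/2$ coordinates are blank. Pin all but $k$ of them arbitrarily. The remaining $k$ have law $\sigma_{D,k}$, where $D=F(\xi)\setminus G_j$ for a set $\xi$ of $n-k$ centers. Since $|D|\ge pL^2/2$, Lemma~\ref{lem:dilute} applies if $k\le\epsilon_0pL^2/2$.

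For larger $k$ we use Lemma~\ref{lem:dense}, with $\lambda_0=2\nu/p$ and $\lambda_1=2\lambda_0$. If the mean of $N$ at activity $\lambda_0\one_D$ were less than $k$, then~\eqref{eq:gnz} and Lemma~\ref{lem:free} would give
\[
\Exp N=\lambda_0\,\Exp\bigl|F(\xi\cup\eta)\setminus G_j\bigr|\ge\lambda_0\bigl(pL^2-|G_j|\bigr)\ge n,
\]
a contradiction. Moreover, $D$ lies in a union of squares of side at most $2\ell$, at mutual distance at least $1$. Under $\mu_a$ with $a\le\lambda_1\one_D$, these squares are independent and hold $O(\ell^2)$ centers each. By Cauchy--Schwarz, $\Var\eta(\varphi)\le C\ell^2\,\Exp\,\eta(\varphi^2)\le C\ell^2\lambda_1\int\varphi^2$, which is~\eqref{eq:si}.

So Lemma~\ref{lem:global} applies to $\sigma(\cdot\mid T_j)$ with $\gamma=0$. The chain rule for each coordinate shows that $\Exp_\theta I(\theta(\cdot\mid T_j))\le I(\theta)$. The second term of~\eqref{eq:split} is therefore at most $C_\ell I(\theta)$.

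\emph{The first term.} Let $\upsilon$ be uniform on $\TT$, and let $\Omega\subseteq\TT^n$ be the set of packings. On the support of $T_j\sigma$, its density relative to $T_j\upsilon^n$ is
\[
\frac{\upsilon^n(\Omega\mid T_j)}{\upsilon^n(\Omega)}\ge\sigma(\text{no center is within distance $1$ of }G_j)\ge\Bigl(1-\frac6{p\ell}\Bigr)^n .
\]
For the first inequality, note that it suffices for the blank coordinates to form a packing outside the $1$-neighborhood of $G_j$. This is at least as likely as the same event for $n$ uniform points of $\TT$. For the second, each center lies in that neighborhood with probability at most $6/(p\ell)$, given all the others. Hence
\[
H(T_j\theta\mid T_j\sigma)\le H(T_j\theta\mid T_j\upsilon^n)+Cn/\ell .
\]
For a single coordinate with law $f\upsilon$,
\[
\frac1\ell\sum_jH\bigl(T_j(f\upsilon)\mid T_j\upsilon\bigr)\le\frac1\ell\sum_j\int_{G_j}(f\log f)_+\dd\upsilon-\log\Bigl(1-\frac2\ell\Bigr)\le\frac{2H(f\upsilon\mid\upsilon)+6}\ell .
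\]
Apply this to the law of $x_i$ given $x_1,\dots,x_{i-1}$, and sum over $i$ using the chain rule and convexity. Since $\upsilon^n(\Omega)\ge p^n$, we have $H(\theta\mid\upsilon^n)\le H(\theta)+Cn$. So the first term of~\eqref{eq:split}, averaged over $j$, is at most $(2H(\theta)+Cn)/\ell$. The lemma follows by taking $\ell$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}(b)]
Let $p$ be as in the last proof, and let $\epsilon$ be as in part (a). Each step moves a given disk with probability at least $p/n$, whatever the current state. So after $T=\lceil(n/p)\log(20n)\rceil$ steps, every disk has moved with probability at least $19/20$. On this event, the configuration consists of $n$ distinct members of the list of $T$ independent uniform proposals. A union bound over their choice shows that its conditional law is at most $2T^n\sigma$. This law has $H=O(n\log n)$.

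From there, \eqref{eq:step} and Lemma~\ref{lem:coarse} give
\[
H(\theta')-\delta n\le\Bigl(1-\frac p{C_\delta n}\Bigr)\bigl(H(\theta)-\delta n\bigr).
\]
With $\delta=\epsilon/100$, after $O(n\log n)$ further steps we reach a law $\theta$ with $H(\theta)\le\epsilon n/50$. Its density exceeds $\eee^{\epsilon n-1}$ with $\theta$-probability at most $(H(\theta)+1)/(\epsilon n-1)\le1/20$. Condition on the complementary event and apply part (a). The total variation distance from $\sigma$ is then at most $1/20+1/20+1/n<1/4$.
\end{proof}

Since $0.29<\rcov$, Lemma~\ref{lem:density} and Theorem~\ref{thm:transfer}(b) prove Theorem~\ref{thm:main}.

\subsection{A Slow Initial State}\label{sec:slow}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Start with the disks at the sites of a square lattice. Its spacing $d=\sqrt{\pi/(4\rho)}$ lies in $(1,1.28]$. Every point of $\TT$ is either at distance less than $1/2$ from a site, or at distance less than $1$ from each of two adjacent sites. Indeed, suppose the nearest site is at distance $r\in[1/2,d/\sqrt2]$. Then one of its four neighbors is at squared distance at most
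\[
r^2+d^2-\sqrt2\,dr\le\frac14+d^2-\frac d{\sqrt2}<1 .
\]

Call a disk \emph{lucky} if, in the first $T$ steps, it is offered a position within distance $1$ of its own site. The probability that some two adjacent disks are both lucky is at most $2n\,(\pi T/(nL^2))^2$. This is below $1/2$ for $T=cn^{3/2}$.

Suppose that no two adjacent disks are lucky. We show by induction that only lucky disks move, and that every disk stays at distance less than $1/2$ from its site. Consider an accepted move of disk $i$ to a point $w$. If $w$ is at distance less than $1/2$ from a site, that site belongs to $i$, since otherwise its own disk would block the move. If not, then $w$ is at distance less than $1$ from two adjacent sites. One of them belongs to an unlucky disk, which has not moved. That disk is not $i$, because this proposal would make it lucky. So it blocks the move, a contradiction.

Thus, with probability at least $1/2$, disk $1$ is within $1/2$ of its site at time $T$. This event has stationary probability $O(1/n)$.
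\end{proof}

\section{Further Improvement}

The density up to which the dynamics mixes in $O(n\log n)$ steps from every start lies between $0.29$ and $0.48$. We have not determined it, and we do not quite reach $\rcov$. By Theorem~\ref{thm:transfer}, reaching $\rcov$ is now a question about equilibrium alone. With the density estimate of Section~\ref{sec:density}, it would suffice to prove Theorem~\ref{thm:gap} at an activity of about $4.4$. Alternatively, one could sharpen that estimate. Approximate equations of state suggest that the true density at activity $10/3$ is near $0.32$, and our proof gives up area by treating every set $A$ as a disk of the same size.

For warm starts there is no such upper limit in our argument, since Theorem~\ref{thm:transfer}(a) applies at every gaseous density. However, condition~\eqref{eq:si} allows arbitrary inhomogeneous activities, and it may fail before the homogeneous gas undergoes its transition. It would be interesting to prove the same conclusion from decay of correlations in the homogeneous model alone.

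\end{document}
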